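\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist{noitemsep,topsep=4pt}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}[lemma]{Assumption}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title{Homogenization of passive tracers\\ in non-Gaussian fractional random fields}
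\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A diffusing particle is carried by an incompressible flow built from a nonlinear function of a Gaussian field with correlations $|t|^{2H-2}|x|^{-\gamma}$. There is no small parameter and no separation of spatial scales. Let $m$ be the Hermite rank of the nonlinearity and $\nu=2(m(H-1)+1)/(2+m\gamma)$. Whenever $\nu>\frac12$, in every dimension $d\ge2$ and for every $m$, we prove that the displacement has exact order $t^\nu$ and that the rescaled trajectory converges in law. The limit solves a differential equation driven by a Hermite random field, which is a distribution in both space and time. It depends on the nonlinearity only through its first non-zero Hermite term, does not depend on the molecular diffusivity, and is not Gaussian if $m\ge2$. The proof rests on a scale-critical regularity estimate for the resolvent and on an energy identity obtained by localising to randomly chosen scales.
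\end{abstract}

{\small\noindent\textit{Keywords:} passive tracer, long range dependence, Hermite rank, superdiffusion, homogenization, non-central limit theorem.

\noindent\textit{MSC:} 60F17, 60K37, 60G18, 60G60, 76F25.}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this article is the long time behaviour of the passive tracer
\begin{equation}\label{sde}
dX_t=V(t,X_t)\,dt+\sqrt{2\kappa}\,dW_t,\qquad X_0=0,\qquad V=\Pi\,e^{\Delta}G(y),
\end{equation}
in $\R^d$, $d\ge2$. The environment $y(t,x)$ is a stationary Gaussian field whose correlations decay like $|t|^{2H-2}|x|^{-\gamma}$, and $W$ is an independent Wiener process. The function $G:\R\to\R^d$ is centred and need not be continuous. The heat operator $e^\Delta$ smooths at unit length, and $\Pi$ is the Leray projection onto divergence free fields. If $G=g\,e_d$, for instance, $V$ is the Darcy flow generated by the smoothed buoyancy $g(y)$. We determine the order of the displacement in the polynomially superdiffusive range and prove that the trajectory has a scaling limit.

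Gehringer and Li \cite{GL} studied the equation $\dot x=\sum_k\alpha_k(\eps)f_k(x)G_k(y_{t/\eps})$, with $y$ a fractional Ornstein--Uhlenbeck process, as a model for such a tracer. They showed that the effective dynamics is decided by the Hermite ranks. A rank $m$ with $H^*(m)=m(H-1)+1>\frac12$ contributes one of the Hermite processes of Dobrushin, Major and Taqqu \cite{DM,Ta}. For later developments see \cite{GLS,AKP}. In this theory the vector fields are smooth on the scale of the motion, so a limit theorem for the drivers can be passed through a continuous solution map. A particle in a turbulent fluid crosses eddies of all sizes, and no such map is available. Does the Hermite rank still govern its motion?

An exponent is easy to guess. The covariance of $V$ decays like $|t|^{2H^*(m)-2}|x|^{-m\gamma}$. If the particle travels a distance $t^\nu$, this covariance, taken at $|x|=t^\nu$, should be of order $t^{2\nu-2}$. This gives
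\begin{equation}\label{nu}
\nu=\frac{2H^*(m)}{2+m\gamma}.
\end{equation}
Formally, $\gamma=0$ returns the exponent of \cite{GL}, and $H=1$ returns the prediction for frozen flows \cite{BG}. The same computation shows the difficulty: at every scale, the particle crosses an eddy in a time comparable to the eddy's lifetime. The problem does not become perturbative under rescaling.

Superdiffusive limit theorems are known when this interaction is absent or weak. Shear flows can be solved explicitly \cite{AM}. For Gaussian flows, fractional Brownian limits were obtained in regimes where the path may be frozen \cite{FK00,FK03}, and in the presence of a large mean flow \cite{KR}. At fixed coupling, Komorowski and Olla \cite{KO} gave upper and lower bounds on the exponent for Gaussian drifts. For frozen flows with critical correlations the superdiffusion is logarithmic \cite{CHT} and the limit is Brownian \cite{ABK24}. The closest result known to us is that of Armstrong, Bou-Rabee and Kuusi \cite{ABK26}. They prove the predicted power law, in a quenched sense, for frozen flows made of independent scales, provided the exponent is sufficiently close to the diffusive one. Our flows depend on time and our statements are annealed, so we do not recover their theorem. On the other hand we need no smallness, the scales of $V$ are dependent, and we obtain convergence to a limit process.

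The proof has two parts. First we show that the resolvent of the environment seen from the particle has spatial regularity of order $\frac1{2\nu}$ in a weighted norm, uniformly under rescaling. The regularity is transferred from the fast modes of $y$ to the position, as in hypoelliptic estimates for kinetic equations \cite{Bo,AAMN}. This gives the exponent.

Second we show that the limiting resolvent equation has only one solution. This amounts to an energy identity at exactly the critical regularity, and our computation follows the commutator arguments of \cite{DL,DR,CCFS}. The obstacle is that the field is unbounded at every scale. For Gaussian drifts and quadratic nonlinearities one usually controls such effects chaos by chaos \cite{KO,CHT,GP}, but a Hermite field of high rank grows too fast with the chaos index for this. We show instead that, off an exponentially small event, the field is of moderate size on at least half of the scales. We then regularise each configuration on those scales only. Random good scales are familiar in quantitative homogenization, see e.g.\ \cite{ABK26}.

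The results are stated in \S\ref{s:main} and the setting is developed in \S\ref{s:pre}. The two parts of the proof occupy \S\ref{s:reg} and \S\ref{s:uni}, and \S\ref{s:hom} concludes. Three auxiliary lemmas are proved in the appendix.

\subsection*{Notation}
\begin{itemize}
\item $\mu=N(0,1)$, and $H_l$ are the Hermite polynomials with leading coefficient $1$.
\item $\|\cdot\|_q$ is the norm of $L^q(\Omega)$, $\|\cdot\|=\|\cdot\|_2$ and $\ip{F,F'}=\E[F\cdot F']$.
\item $\Pi(K)=I-K\otimes K/|K|^2$ is the symbol of $\Pi$.
\item $A\lesssim A'$ means $A\le CA'$, where $C$ may depend on the data of \eqref{sde} but not on $\eps$ or on the scales involved.
\end{itemize}

\section{Formulation of main results}\label{s:main}

Fix $d\ge2$, $H\in(\frac12,1)$, $\gamma>0$ and $\kappa>0$. On $\R^d\times(0,\infty)$ let $\sigma(dk,dr)=|k|^{\gamma-d}r^{1-2H}\,dk\,dr$.

\begin{assumption}\label{ass}
The field $y$ is centred Gaussian with
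\[
\E[y(t,x)y(0,0)]=\int e^{ik\cdot x-r|t|}\,a(k,r)^2\,\sigma(dk,dr).
\]
The function $a\ge0$ is bounded, measurable, even in $k$ and zero for large $|k|$. It satisfies $\int a^2d\sigma=1$ and has a limit $a_0>0$ at the origin. The function $G=\sum_{l\ge m}c_lH_l$ has coefficients $c_l\in\R^d$, with $m\ge1$ and $c_m\neq0$.
\end{assumption}

For example, if $a^2$ is $e^{-r}$ times a smooth cut-off in $k$ and $\gamma<d$, the covariance is $(1+|t|)^{2H-2}R(x)$ with $R(x)\sim C|x|^{-\gamma}$.

Let $\nu$ be given by \eqref{nu}. If $\nu>\frac12$, then $\nu<1$, $H^*(m)>\frac12$ and $m\gamma<2\le d$. In this case we fix an integer $B$ and set
\begin{equation}\label{par}
\delta=\frac1B\le\frac16\min\Big(\nu-\frac12,\,1-H\Big),\qquad \alpha=\frac12-3\delta,\qquad p=2(d+3)B^2 .
\end{equation}

\subsection{Homogenization}

The rescaled trajectory $X^\eps_t=\eps^\nu X_{t/\eps}$ solves \eqref{sde} with $V$ and $\kappa$ replaced by
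\[
V^\eps(t,x)=\eps^{\nu-1}V(t/\eps,x/\eps^\nu),\qquad \kappa_\eps=\kappa\,\eps^{2\nu-1}.
\]
The fields $V^\eps$ converge to a divergence free Hermite field $V^0$ of rank $m$. It is defined in \S\ref{s:field} together with its regularisations $V^0_{[s]}$, $s=1,\frac12,\frac14,\dots$, which are continuous fields.

\begin{main}\label{A}
Let Assumption \ref{ass} hold with $\nu>\frac12$ and $G\in L^p(\mu)$.
\begin{enumerate}[label=(\alph*)]
\item As $\eps\to0$, $X^\eps$ converges in law in $C([0,\infty);\R^d)$ to a process $Z$. The law of $Z$ depends only on $d,H,\gamma,m$ and the vector $c=a_0^mc_m$.
\item $Z$ is $\nu$-self-similar with stationary increments, and $\PP(Z_1=0)=0$. For all large $t$,
\[
t^\nu\lesssim\E|X_t|\le(\E|X_t|^2)^{1/2}\lesssim t^\nu .
\]
\item $Z$ can be coupled with $V^0$ so that $\dot Z=V^0(t,Z)$, in the sense that for every $T>0$
\[
Z_T=\lim_{s\to0}\int_0^TV^0_{[s]}(t,Z_t)\,dt\qquad\text{in }L^2.
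\]
\item If $m\ge2$, then $Z$ is not a Gaussian process.
\end{enumerate}
\end{main}

\begin{remark}\label{rem}\leavevmode
\begin{enumerate}
\item The threshold is sharp. If $\nu<\frac12$ and $G$ has all moments, then $\E|X_t|^2\lesssim t$; see \S\ref{a:res}.
\item No regularity of $G$ and no fast decay of its chaos expansion is needed. Every centred measurable $G$ of polynomial growth is admissible.
\item The time covariance of $y$ is a mixture of exponentials. It has the tail of the fractional Ornstein--Uhlenbeck covariance, but that covariance itself is not of this form. We do not treat $\kappa=0$ or $\nu=\frac12$.
\end{enumerate}
\end{remark}

\subsection{The effective resolvent}

The law of $Z$ is identified by the next theorem. Here $-S$ is the generator of the Gaussian environment, $\cE$ is its Dirichlet form, and $L^\eps=-S+\kappa_\eps\Delta+V^\eps\cdot\nabla$ generates the environment seen from $X^\eps$. All three are introduced in \S\ref{s:pre}.

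\begin{main}\label{B}
Under the assumptions of Theorem \ref{A}, for every bounded $f$ the equation
\[
u+Su-V^0\cdot\nabla u=f
\]
has exactly one solution in the sense of Definition \ref{d:sol}. It satisfies $\|u\|^2+\cE(u)=\ip{f,u}$, and $(1-L^\eps)^{-1}f\to u$ in $L^2$.
\end{main}

\subsection{Examples}

Take $H=\frac89$, $\gamma=\frac13$ and $G=g\,e_d$. For $g(y)=\operatorname{sgn}y$ the rank is $1$ and $\nu=\frac{16}{21}$. For $g(y)=|y|-\sqrt{2/\pi}$ the rank is $2$, $\nu=\frac7{12}$, and $Z$ is a non-Gaussian process driven by a Rosenblatt field. For $g=H_3$ we get $\nu=\frac49$, so the displacement is at most diffusive. Yet $H^*(3)=\frac23$, so in the model of \cite{GL} this last function produces a Hermite process.

\section{Preliminaries}\label{s:pre}

The assumptions of Theorem \ref{A} are in force from now on.

\subsection{The Gaussian space}

Let $\omega$ be an isonormal Gaussian process over the real Hilbert space of $\phi\in L^2(\sigma)$ with $\phi(-k,r)=\overline{\phi(k,r)}$, and let $I_l$ be its multiple integrals. We call $(k,r)$ a \emph{mode} and $r$ its \emph{rate}. Modes with rates in disjoint sets are independent. We use hypercontractivity in the form $\|F\|_q\le(q-1)^{l/2}\|F\|$, for $q\ge2$ and $F$ of chaos degree at most $l$ \cite{Ja}.

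For a kernel in $l$ modes write $K=k_1+\dots+k_l$. The spatial shift $\tau_x$ multiplies the kernel by $e^{iK\cdot x}$, and the operator $S$ multiplies it by $r_1+\dots+r_l$. The operator $-S$ generates a stationary Ornstein--Uhlenbeck process $\omega_t$. A random variable $F$ is identified with the stationary field $F(t,x)=F(\tau_x\omega_t)$. In this way $y=I_1(a)$ and $H_l(y)=I_l(a^{\otimes l})$.

To record the position of the particle, fix $\xi_1,\dots,\xi_n\in\R^d$. We include in $\omega$ an independent uniform variable $\vartheta\in(\R/2\pi\mathbb Z)^n$, constant in time, on which $\tau_x$ acts by $\vartheta_j\mapsto\vartheta_j+\xi_j\cdot x$. No constant below depends on this choice.

Let $\nabla$ be the generator of the shifts and $\Delta=\nabla\cdot\nabla$. The form $\cE(F)=\ip{F,SF}$ has domain $\cH$ and equals $\E\Gamma(F)$, where $\Gamma(F)=\int r|D_{k,r}F|^2d\sigma$ and $D$ is the Malliavin derivative. We use three commuting families of symmetric Markov operators:
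\[
P_t=e^{t^{2\nu}\Delta},\qquad J_t=(1+tS)^{-1},\qquad E_t=\E[\,\cdot\mid\vartheta\text{ and the modes with }r\le1/t\,].
\]
They commute with $S$ and $\tau_x$, and $E_sE_t=E_{\max(s,t)}$. Moreover
\begin{equation}\label{gap}
S\ge1/t\quad\text{on the range of }1-E_t .
\end{equation}

\emph{When $s$ and $t$ denote scales, they range over $\{1,\frac12,\frac14,\dots\}$.} Put $f_{[s]}=P_sE_sf$, and define the Gaussian average $\tilde P_s$ by $P_s=\tilde P_sP_{s/2}$. Then $f_{[s]}=\tilde P_sE_sf_{[s/2]}$, so
\begin{equation}\label{tele}
\ip{f_{[s/2]}-f_{[s]},F}=\ip{(1-E_s)f_{[s/2]},F}+\ip{E_sf_{[s/2]},(1-\tilde P_s)F}.
\end{equation}

\subsection{Hermite fields}\label{s:field}

By \eqref{nu}, $m(\nu\gamma+2-2H)=2-2\nu$. Rescaling the modes, we can therefore realise all the fields $V^\eps$, $0<\eps\le1$, on one space:
\begin{equation}\label{Veps}
V^\eps=\sum_{l\ge m}\eps^{(l-m)(1-\nu)/m}\,I_l\big(e^{-\eps^{2\nu}|K|^2}\,\Pi(K)c_l\;a_\eps^{\otimes l}\big),\qquad a_\eps(k,r)=a(\eps^\nu k,\eps r).
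\end{equation}
Write $V^\eps=U^\eps+R^\eps$, where $U^\eps$ is the term $l=m$. Both parts are divergence free.

The \emph{Hermite field} is $V^0=U^0=I_m(\Pi(K)c)$, and we set $R^0=0$, $\kappa_0=0$. Its kernel is not square integrable, but the kernel of $V^0_{[s]}$ is. We define
\[
\ip{V^0,F}=\lim_{s\to0}\ip{V^0_{[s]},F}
\]
whenever the limit exists.

The multiplier $\Pi$ is bounded on $L^p(\Omega)$, by the Calder\'on--Zygmund theorem and transference \cite{Ca}. So for $\eps>0$ the fields $U^\eps$, $R^\eps$ and all their spatial derivatives belong to $L^p$. For these fields the analogous limit is the usual pairing, for every $F\in L^{4/3}$.

\begin{lemma}[see \S\ref{a:field}]\label{l:field}
The following hold uniformly in $\eps\in[0,1]$.
\begin{enumerate}[label=(\alph*)]
\item $\|U^\eps_{[s]}\|_p\lesssim s^{\nu-1}$ and $\|R^\eps_{[s]}\|_p\lesssim s^{\nu-1}\min(1,\eps/s)^{1-H}$.
\item For each $s$, $V^\eps_{[s]}\to V^0_{[s]}$ in $L^p$ as $\eps\to0$.
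\item There is $C_0\ge1$ with the following property. For every scale $t\ge C_0\eps$ there are $\phi_1,\dots,\phi_d$ in the $m$-th chaos of the modes with $|k|\le t^{-\nu}$ and $1/t<r\le2/t$, such that $\|\phi_i\|\lesssim1$ and
\[
\ip{U^\eps,F\,\nabla(g\phi_i)}=t^{\nu-1}\ip{F,\partial_ig}
\]
whenever $F=E_tF\in L^2$, $g=E_tg$, and $g,\nabla g$ are bounded.
\end{enumerate}
\end{lemma}

\subsection{The environment seen from the particle}

Let $\eps>0$. Since $p>d$, Sobolev's inequality on unit cubes shows that $\sup_x(1+|x|)^{-1}(|V^\eps|+|\nabla V^\eps|)(t,x)$ belongs to $L^p$. Hence the equation for $X^\eps$ defines a global flow, and this flow preserves volume. We use the classical consequences \cite{PS,Zi,KLO}. For each fixed time $t$,
\begin{equation}\label{lumley}
(\tau_{X^\eps_t}\omega_{t'})_{t'\ge0}\ \text{ has the law of }\ (\omega_{t'})_{t'\ge0}.
\end{equation}
The process $\eta_t=\tau_{X_t^\eps}\omega_t$ is stationary and Markov, and $X^\eps$ has stationary increments. Let $T^\eps_t$ be the semigroup of $\eta$ and $L^\eps$ its generator.

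A \emph{test function} is an $F$ with $F,\nabla F\in\cH\cap L^4$ and $\nabla^2F\in L^2$.

\begin{lemma}[see \S\ref{a:res}]\label{l:res}
Let $\eps,\lambda>0$, $f\in L^2$ and $u=(\lambda-L^\eps)^{-1}f$. For every test function $F$ and every time $T\le1/\lambda$,
\begin{gather}
\lambda\|u\|^2+\cE(u)+\kappa_\eps\|\nabla u\|^2\le\ip{f,u},\label{energy}\\
\ip{\lambda u-f,F}+\cE(u,F)+\kappa_\eps\ip{\nabla u,\nabla F}+\ip{V^\eps,u\nabla F}=0,\label{weak}\\
\Big\|\int_0^Tf(\eta_t)\,dt\Big\|^2\lesssim\lambda^{-1}\ip{f,u}.\label{KV}
\end{gather}
\end{lemma}

\section{Regularity of the resolvent}\label{s:reg}

In this section $\eps\in[0,1]$, and we usually omit it from the notation.

\subsection{Weights}

We need weights which dominate the field at a given scale and change little under the averages at that scale. Let $\varrho$ be the probability density proportional to $(1+|x|^2)^{-(d+1)/2}$. Put $\varrho_t(x)=t^{-d\nu}\varrho(x/t^\nu)$ and $\varrho_t*F=\int\varrho_t(x)\tau_xF\,dx$. Define
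\begin{equation}\label{h}
h_t=\varrho_t*A_t\Big(1+\sum_{s\le t}\frac stE_s\Big)\sum_{s\le t}\frac st\,\beta_s,\qquad w_t=h_t^{1/p},
\end{equation}
where
\begin{align*}
A_t&=1+J_t, &\beta_s&=1+|s^{1-\nu}U_{[s/2]}|^p+|s^{1-\nu}(s/\eps)^\delta R_{[s/2]}|^p &&\text{if }\eps>0,\\
A_t&=J_t, &\beta_s&=1+|s^{1-\nu}(1+sS)U_{[s/2]}|^p &&\text{if }\eps=0.
\end{align*}
Clearly $h_t\ge1$. Lemma \ref{l:field}(a) gives $\E h_t\lesssim1$. For $\eps=0$ we use here hypercontractivity and the bound $sS\le2m$ on the kernel of $U_{[s/2]}$.

\begin{lemma}\label{l:w}
For $s\le t$ and $x\in\R^d$:
\begin{enumerate}[label=(\alph*)]
\item $|U_{[s]}|\lesssim s^{\nu-1}w_s$ and $|R_{[s]}|\lesssim s^{\nu-1}(\eps/s)^\delta w_s$.
\item $w_s\lesssim(t/s)^{\delta^2}w_t$ and $\tau_xw_t\lesssim(1+|x|/t^\nu)^{\delta^2}w_t$.
\item $E_sh_t\lesssim(t/s)h_t$ and $J_{t/2}h_t\lesssim h_t$.
\item For $|b|\le p/2$, the operators $E_t$, $J_{t/2}$ and $t^{j\nu}\nabla^jP_t$, $j\le2$, are uniformly bounded for the norm $F\mapsto\|w_t^bF\|$.
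\end{enumerate}
\end{lemma}

\begin{proof}
Inequalities between operators are meant pointwise on non-negative functions.

(a) Apply Jensen's inequality to $U_{[s]}=\tilde P_sE_sU_{[s/2]}$ and to the same formula for $R$. The kernel of $\tilde P_s$ is $\lesssim\varrho_s$. If $\eps=0$, first insert $J_s(1+sS)$.

(b) We have $\varrho_s\le(t/s)^d\varrho_t$ and $J_s\le(t/s)J_t$. Each of the last two factors in \eqref{h} also loses at most $t/s$. So $h_s\le(t/s)^{d+3}h_t$. The second bound follows from $\varrho(x'-x)\lesssim(1+|x|)^{d+1}\varrho(x')$.

(c) Let $M=1+\sum_{s'\le t}(s'/t)E_{s'}$. Then $E_sM\le3E_s+M\le4(t/s)M$. Also $J_{t/2}\le2J_t$ and $J_{t/2}J_t=2J_t-J_{t/2}\le2J_t$.

(d) Let $T$ be $E_t$ or $J_{t/2}$, and let $b\ge0$. By (c) and Jensen's inequality $Tw_t^{2b}\lesssim w_t^{2b}$. Hence $\|w_t^bTF\|^2\le\E[F^2\,Tw_t^{2b}]\lesssim\|w_t^bF\|^2$. Negative $b$ follow by duality. For $\nabla^jP_t$ use (b) and Minkowski's inequality.
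\end{proof}

\subsection{Pairing the field with a product}

An \emph{increment} is an operator $\dd=1-E_s$, of size $|\dd|=s$, or $\dd=1-\tau_x$, of size $|\dd|=|x|^{1/\nu}$. For $|b|\le B+1$ set
\[
[F]_{t,b}=\|w_t^bF\|+\sup_{0<|\dd|\le t}(t/|\dd|)^\alpha\,\|w_t^b\,\dd F\|,\qquad\qquad |f|_*=\sup_ss^{\frac12-4\delta}\|f_{[s]}\|_4 .
\]
By Lemma \ref{l:w}(b), the bound $\|w_t^b\dd F\|\lesssim(|\dd|/t)^\alpha[F]_{t,b}$ also holds for spatial increments of size larger than $t$.

\begin{lemma}\label{l:prod}
Let $b_1+b_2=1$ and $M=[F_1]_{t,b_1}[F_2]_{t,b_2}<\infty$. Then $\ip{U_{[s]},F_1F_2}$ and $\ip{R_{[s]},F_1F_2}$ converge as $s\to0$, and
\[
|\ip{U,F_1F_2}|\lesssim t^{\nu-1}M,\qquad|\ip{R,F_1F_2}|\lesssim(\eps/t)^\delta\,t^{\nu-1}M .
\]
If $t=1$, then $|\ip{V-V_{[s]},F_1F_2}|\lesssim s^\delta M$. Finally, for $f\in L^4$,
\begin{equation}\label{dual}
|\ip{f,F}|\lesssim t^{4\delta-\frac12}\,|f|_*\,[F]_{t,-B}.
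\end{equation}
\end{lemma}

\begin{proof}
We telescope from the scale $t$ using \eqref{tele}. The first term $\ip{U_{[t]},F_1F_2}$ is $\lesssim t^{\nu-1}M$ by Lemma \ref{l:w}(a). For $s\le t$ the same lemma gives
\[
|U_{[s/2]}|+|E_sU_{[s/2]}|\lesssim s^{\nu-1}(t/s)^{\delta^2}w_t .
\]
In the first term on the right of \eqref{tele} we may replace $F_1F_2$ by $F_1F_2-E_sF_1\,E_sF_2$. The second term involves an average of $F_1F_2-\tau_xF_1\,\tau_xF_2$ over a Gaussian $x$ of size $s^\nu$. Each of these differences is bounded by
\[
|F_1||\dd F_2|+|F_2||\dd F_1|+|\dd F_1||\dd F_2|
\]
for the corresponding increment. Splitting $w_t=w_t^{b_1}w_t^{b_2}$, the Cauchy--Schwarz inequality gives
\[
|\ip{U_{[s/2]}-U_{[s]},F_1F_2}|\lesssim t^{\nu-1}(s/t)^{\nu-1+\alpha-\delta^2}M\le t^{\nu-1}(s/t)^{2\delta}M .
\]
For $R$ there is an extra factor $(\eps/t)^\delta(t/s)^\delta$. Summing over $s$ proves the first assertions.

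For \eqref{dual}, use \eqref{tele} with H\"older's inequality in $L^4\times L^{4/3}$, and note that $\|F'\|_{4/3}\le\|w_t^B\|_4\|w_t^{-B}F'\|$ for any $F'$. The term of scale $s$ is $\lesssim s^{4\delta-1/2}(s/t)^\alpha|f|_*[F]_{t,-B}$, which is summable.
\end{proof}

\subsection{The regularity estimate}

\begin{definition}\label{d:sol}
For $\eps>0$ and $f\in L^4$, the \emph{solution} is $u=(1-L^\eps)^{-1}f$. For $\eps=0$ and bounded $f$, a \emph{solution} is a $u\in\cH\cap L^\infty$ such that
\begin{equation}\label{class}
\sup_{\dd}\,|\dd|^{\delta-\frac12}\|\dd u\|<\infty
\end{equation}
and \eqref{weak} holds for all test functions, with $\lambda=1$ and without the term containing $\kappa_\eps$.
\end{definition}

The pairing in this definition is meaningful. Test functions have $[\nabla F]_{1,0}<\infty$, and by H\"older's inequality
\begin{equation}\label{u11}
\|w_1\dd u\|\le\|w_1^B\dd u\|^\delta\|\dd u\|^{1-\delta}\lesssim\|u\|_\infty^\delta\|\dd u\|^{1-\delta}.
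\end{equation}
So \eqref{class} gives $[u]_{1,1}<\infty$, and Lemma \ref{l:prod} applies. In both cases we write the equation as
\begin{equation}\label{eq}
\Lambda(F)+\ip{V,u\nabla F}=0,\qquad\Lambda(F)=\ip{u-f,F}+\cE(u,F)+\kappa_\eps\ip{\nabla u,\nabla F}.
\end{equation}
We measure a solution by the quantity
\[
\cY_t=\ip{u,S\min(1,tS)u}^{1/2}+\kappa_\eps^{1/2}\|\nabla u\|+t^{1/2}\|u\|+t^{4\delta}|f|_*,
\]
again without the $\kappa_\eps$ term if $\eps=0$. It increases with $t$. If $\eps=0$, it tends to $0$ with $t$. By \eqref{gap} and the spectral theorem,
\begin{equation}\label{fast}
t^{1/2}\cE((1-E_t)u)^{1/2}+\|(1-E_t)u\|+\|(1-J_{t/2})u\|\lesssim t^{1/2}\cY_t .
\end{equation}
The next proposition says that spatial averaging costs no more than averaging over the fast modes.

\begin{proposition}\label{p:reg}
Every solution satisfies, for $|\dd|\le t$,
\[
\|w_t^{-B}\dd u\|\lesssim t^{1/2}(|\dd|/t)^\alpha\,\cY_t,\qquad[u-P_tu]_{t,-B}+t^\nu[\nabla P_tu]_{t,-B}\lesssim t^{1/2}\cY_t .
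\]
\end{proposition}

\begin{proof}
Set
\[
\mathsf x_t=t^{\nu-\frac12}\|w_t^{-B}\nabla P_tu\|,\qquad\cX_t=\cY_t+\sup_{s\le t}(s/t)^\delta\,\mathsf x_s .
\]
This is finite, because $\nabla u\in L^2$ if $\eps>0$, and by \eqref{class} if $\eps=0$. We prove the claims with $\cX_t$ in place of $\cY_t$, and then show that $\cX_t\lesssim\cY_t$.

\medskip\noindent\textbf{A. Increments.} For $s\le t$, Lemma \ref{l:w}(b) gives
\[
s^\nu\|w_t^{-B}\nabla P_su\|\lesssim t^{1/2}(s/t)^{\frac12-2\delta}\cX_t .
\]
Since $u-P_su=\sum_{s'\le s}(1-\tilde P_{s'})P_{s'/2}u$, the norm $\|w_t^{-B}(u-P_su)\|$ obeys the same bound. For a spatial increment, split $u=P_su+(u-P_su)$ with $s/2<|\dd|\le s$. For the other increments use \eqref{fast}. We obtain
\begin{equation}\label{incr}
\|w_t^{-B}\dd u\|\lesssim t^{1/2}(|\dd|/t)^{\frac12-2\delta}\cX_t,\qquad|\dd|\le t.
\end{equation}
Let $T$ be one of $1-E_t$, $1-P_t$ and $t^\nu\nabla P_t$. We have just seen that $\|w_t^{-B}Tu\|\lesssim t^{1/2}\cX_t$. The operator $T$ commutes with increments, so by Lemma \ref{l:w}(d) the bound \eqref{incr} holds for $Tu$ as well. Now use $\|w_t^{1-B}F\|\le\|F\|^\delta\|w_t^{-B}F\|^{1-\delta}$, together with $\|\dd Tu\|\le2\|Tu\|$ and $(\frac12-2\delta)(1-\delta)\ge\alpha$. This gives
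\begin{equation}\label{interp}
[Tu]_{t,-B}\lesssim t^{1/2}\cX_t,\qquad[Tu]_{t,1-B}\lesssim\|Tu\|^\delta\,(t^{1/2}\cX_t)^{1-\delta}.
\end{equation}

\medskip\noindent\textbf{B. A test function.} We claim that
\begin{equation}\label{claim}
\mathsf x_t\lesssim\cY_t^\delta\,\cX_t^{1-\delta}.
\end{equation}
If $t<C_0\eps$, then $\mathsf x_t\lesssim\kappa_\eps^{1/2}\|\nabla u\|\le\cY_t$ and the claim holds. Let $t\ge C_0\eps$. By \eqref{fast}, replacing $u$ by $E_tJ_{t/2}u$ changes $\mathsf x_t$ by $O(\cY_t)$. By duality,
\[
\mathsf x_t\lesssim\cY_t+t^{\nu-\frac12}\sup_{i,g}|\ip{E_tu,\partial_i\bar g}|,\qquad\bar g=P_tE_tJ_{t/2}\,g,
\]
where $g$ runs over bounded functions with $\|w_t^Bg\|\le1$.

Take the test function $F=\bar g\phi_i$, with $\phi_i$ from Lemma \ref{l:field}(c). Its two factors depend on disjoint sets of modes. Hence $E_tF=0$, $E_{t/2}F=F$ and $\cE(F)\lesssim1/t$. For $j,j'\le2$, the conditional Cauchy--Schwarz inequality and Lemma \ref{l:w}(c),(d) give
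\[
\E\big[w_t^{2B}|\nabla^j\bar g|^2|\nabla^{j'}\phi_i|^2\big]\le\|\nabla^{j'}\phi_i\|_4^2\;\E\big[|\nabla^j\bar g|^2(E_tw_t^{4B})^{1/2}\big]\lesssim t^{-2(j+j')\nu}.
\]
Consequently
\begin{equation}\label{test}
[F]_{t,B}+t^\nu[\nabla F]_{t,B}\lesssim1 .
\end{equation}

\medskip\noindent\textbf{C. Using the equation.} By Lemma \ref{l:field}(c) and \eqref{eq},
\[
t^{\nu-1}\ip{E_tu,\partial_i\bar g}=-\Lambda(F)-\ip{U,(u-E_tu)\nabla F}-\ip{R,u\nabla F}.
\]
To prove \eqref{claim} we bound each term on the right by $t^{-1/2}\cY_t^\delta\cX_t^{1-\delta}$.

Since $E_tF=0$, we have $\cE(u,F)=\cE((1-E_t)u,F)$. Also $\kappa_\eps^{1/2}t^{-\nu}\lesssim t^{-1/2}$. So \eqref{fast}, \eqref{dual} and \eqref{test} give $|\Lambda(F)|\lesssim t^{-1/2}\cY_t$.

By Lemma \ref{l:prod} and \eqref{test}, the second term is $\lesssim t^{-1}[u-E_tu]_{t,1-B}$. The required bound follows from \eqref{interp} and \eqref{fast}.

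The third term is present only if $\eps>0$. As $R$ is divergence free,
\[
\ip{R,u\nabla F}=\ip{R,(u-P_tu)\nabla F}-\ip{R,F\,\nabla P_tu}.
\]
For $T=1-P_t$ and $T=t^\nu\nabla P_t$ we have $\|Tu\|\lesssim t^\nu\|\nabla u\|\lesssim t^{1/2}(t/\eps)^{\nu-1/2}\cY_t$. By Lemma \ref{l:prod} and \eqref{interp}, the third term is therefore
\[
\lesssim(\eps/t)^\delta(t/\eps)^{\delta(\nu-\frac12)}\,t^{-1/2}\cY_t^\delta\cX_t^{1-\delta}\le t^{-1/2}\cY_t^\delta\cX_t^{1-\delta}.
\]
This proves \eqref{claim}.

Finally apply \eqref{claim} at every scale $s\le t$, using $\cY_s\le\cY_t$ and $\cX_s\le(t/s)^\delta\cX_t$. We get $\cX_t\lesssim\cY_t^\delta\cX_t^{1-\delta}$. Since $\cX_t$ is finite, $\cX_t\lesssim\cY_t$.
\end{proof}

\begin{corollary}\label{c:reg}
Let $\eps>0$, $f\in L^4$ and $u=(1-L^\eps)^{-1}f$. Then
\[
\ip{f,u}\lesssim|f|_*^2,\qquad\|\dd u\|\lesssim|\dd|^{\frac12-\delta}\|f\|_\infty .
\]
\end{corollary}

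\begin{proof}
By \eqref{dual} and Proposition \ref{p:reg}, $\ip{f,u}\lesssim|f|_*[u]_{1,-B}\lesssim|f|_*\cY_1$. By \eqref{energy}, $\cY_1\lesssim\ip{f,u}^{1/2}+|f|_*$. This gives the first bound, and also $\cY_1\lesssim|f|_*\le\|f\|_\infty$.

Since $\|u\|_\infty\le\|f\|_\infty$, the second bound is trivial for $|\dd|>1$. If $t/2<|\dd|\le t$, H\"older's inequality gives
\[
\|\dd u\|\le\|w_t^{-B}\dd u\|^{1-2\delta}\,\|w_t^{B^2/2}\dd u\|^{2\delta}\lesssim t^{\frac12-\delta}\|f\|_\infty .\qedhere
\]
\end{proof}

\section{The effective resolvent}\label{s:uni}

Until \S\ref{s:B} we take $\eps=0$. Then $h_t$ has chaos degree at most $mp$, and $\|h_t\|\lesssim1$. Proposition \ref{p:reg} gives a bound with no loss only where $h_t$ is bounded. The next lemma says that this happens on many scales.

\begin{lemma}[see \S\ref{a:good}]\label{l:good}
There is $N$ such that, for every $n\ge1$, the event
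\[
\mathcal A_n=\big\{h_{2^{-j}}>N\text{ for more than half of the indices }n<j\le2n\big\}
\]
has probability at most $e^{-n/\delta}$.
\end{lemma}

We fix this $N$.

\subsection{Cut-off functions}

A function $\psi\in\cH$ is a \emph{$t$-multiplier} of norm at most $M$ if $|\psi|+t^\nu|\nabla\psi|\le M$ and
\[
\E[\Gamma(\psi)F^2]\le M^2\big(\cE(F)+t^{-1}\|F\|^2\big)\qquad\text{for all }F\in\cH\cap L^\infty .
\]
By the chain rule, averages, products and smooth functions of multipliers of norm $O(1)$ are multipliers of norm $O(1)$. A $t$-multiplier is an $s$-multiplier for $s\le t$, with no larger norm.

Fix a smooth $\chi:\R_+\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $\chi_t=\chi(h_t/N)$.

\begin{lemma}\label{l:cut}
The functions $\chi_t$ and $t^\nu\partial_i\chi_t$ are $t$-multipliers of norm $O(1)$.
\end{lemma}

\begin{proof}
We use the Hardy inequality attached to a supersolution, cf.\ \cite{Fi}. Suppose that $h\ge1$ is in the domain of $S$ and $(1+tS)h\ge0$. Pairing with $F^2/h$ gives
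\[
0\le t^{-1}\|F\|^2+2\,\E[F\,\Gamma(h,F)/h]-\E[F^2\Gamma(h)/h^2],
\]
and hence
\begin{equation}\label{hardy}
\E[F^2\Gamma(h)/h^2]\le4\cE(F)+2t^{-1}\|F\|^2 .
\end{equation}
This applies to $h_t$, because $A_t=J_t$. Also $|\nabla^jh_t|\lesssim t^{-j\nu}h_t$ for $j\le2$, because $|\nabla^j\varrho|\lesssim\varrho$. So $\tilde\chi(h_t/N)$ is a multiplier for every smooth $\tilde\chi$ of compact support.

Next let $h'=Ch_t+t^\nu\partial_ih_t$ with $C$ large. It has the form \eqref{h} with $\varrho$ replaced by a comparable positive kernel. So $h'$ is comparable to $h_t$ and satisfies \eqref{hardy}. It follows that $t^\nu\partial_ih_t/h_t=h'/h_t-C$ is a multiplier. Finally, $t^\nu\partial_i\chi_t$ is the product of this function with $(h_t/N)\chi'(h_t/N)$.
\end{proof}

\subsection{The energy identity}

Fix a solution $u$. In this subsection constants may depend on $u$ and $f$. If $\psi$ and its first derivatives are multipliers, define the \emph{defect}
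\[
\cD(\psi)=2\Lambda(u\psi)+\ip{V,u^2\nabla\psi}.
\]
The pairing exists by Lemma \ref{l:prod} and \eqref{u11}, since $u^2$ also satisfies \eqref{class}. The defect would vanish if $u$ were smooth. Our aim is to show that $\cD(1)=0$.

\begin{lemma}\label{l:def}
Suppose that $\psi$ and $t^\nu\partial_i\psi$, $i\le d$, are $t$-multipliers of norm $O(1)$ which vanish on $\{h_t>2N\}$. Then $\cD(\psi)\to0$ as $t\to0$, uniformly in such $\psi$.
\end{lemma}

\begin{proof}
Put $v=P_tu$, $z=u-v$ and $o_t=\cY_t+\cE(z)^{1/2}$. Then $o_t\to0$ as $t\to0$. We have the identity
\[
u^2\nabla\psi-2u\nabla(v\psi)+\nabla(v^2\psi)=z^2\nabla\psi-2z\psi\nabla v .
\]
Now $v\psi$ is a test function, and $\ip{V,\nabla(v^2\psi)}=0$. So \eqref{eq} yields
\begin{equation}\label{defect}
\cD(\psi)=2\Lambda(z\psi)+\ip{V,z^2\nabla\psi}-2\ip{V,z\psi\nabla v}.
\end{equation}
Let $\psi'$ be $\psi$ or $t^\nu\partial_i\psi$. We claim that
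\begin{equation}\label{local}
\cE(z\psi')^{1/2}+t^{-1/2}[z\psi']_{t,B+1}\lesssim o_t .
\end{equation}
Given this, $|\Lambda(z\psi)|\lesssim o_t$. By Lemma \ref{l:prod} with $b_1=-B$, $b_2=B+1$, and by Proposition \ref{p:reg}, the other two terms in \eqref{defect} are $\lesssim t^{\nu-1}t^{-\nu}(t^{1/2}o_t)^2=o_t^2$. It remains to prove \eqref{local}.

Let $F=zw_t^{-B}$. Proposition \ref{p:reg} gives $\|F\|\lesssim t^{1/2}o_t$. By the chain rule and \eqref{hardy},
\[
\cE(F)\le2\cE(z)+2(B/p)^2\big(4\cE(F)+2t^{-1}\|F\|^2\big).
\]
As $8(B/p)^2\le\frac12$, we get $\cE(F)\lesssim o_t^2$. Both $\psi'$ and $\Gamma(\psi')$ vanish on $\{h_t>2N\}$, and elsewhere $|z|\lesssim|F|$. The multiplier property therefore gives
\[
\cE(z\psi')\lesssim o_t^2,\qquad\|h_t^{1/2}z\psi'\|\lesssim t^{1/2}o_t .
\]
This controls all of \eqref{local} except the increments of $z\psi'$.

Let $\dd=1-\tau_x$ with $|x|\le t^\nu$. Then $\dd(z\psi')=\psi'\dd z+(\tau_xz)\,\dd\psi'$. By Lemma \ref{l:w}(b) this is supported where $w_t\lesssim1$, and $|\dd\psi'|\lesssim|x|/t^\nu$. So $\|w_t^{B+1}\dd(z\psi')\|\lesssim(|\dd|/t)^\alpha[z]_{t,-B}$, as required.

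Let $\dd=1-E_s$ with $s\le t$. By \eqref{gap} and Lemma \ref{l:w}(c),
\[
\|\dd(z\psi')\|\lesssim(s/t)^{1/2}\,t^{1/2}o_t,\qquad\|h_t^{1/2}\dd(z\psi')\|\lesssim(t/s)^{1/2}\,t^{1/2}o_t .
\]
Interpolate with weight $2(B+1)/p\le\delta$ on the second bound. This gives $\|w_t^{B+1}\dd(z\psi')\|\lesssim(s/t)^{1/2-\delta}t^{1/2}o_t$, and \eqref{local} follows.
\end{proof}

\begin{proposition}\label{p:energy}
Every solution for $\eps=0$ satisfies $\|u\|^2+\cE(u)=\ip{f,u}$.
\end{proposition}

\begin{proof}
We decompose the constant $1$ according to the scales on which $h_t$ is small. Fix a smooth $\Theta$ with $\Theta(0)=0$ and $\Theta=1$ on $[1,\infty)$. With $t_j=2^{-j}$ and $n\le j\le2n$, set
\[
N_j=\frac2n\sum_{n<i\le j}\chi_{t_i},\qquad\psi_j=\Theta(N_j)-\Theta(N_{j-1})\quad(j>n),\qquad\psi_*=1-\Theta(N_{2n}).
\]
Then $1=\sum_{n<j\le2n}\psi_j+\psi_*$. By Lemma \ref{l:cut}, $N_j$ and $t_j^\nu\nabla N_j$ are $t_j$-multipliers of norm $O(1)$. Since
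\[
n\psi_j=2\chi_{t_j}\int_0^1\Theta'\big((1-\theta)N_{j-1}+\theta N_j\big)\,d\theta,
\]
Lemma \ref{l:def} applies to $n\psi_j$ at the scale $t_j$. Hence $\sum_j\cD(\psi_j)\to0$ as $n\to\infty$.

Now let $t=t_{2n}=4^{-n}$ and $\pi_n=\PP(\mathcal A_n)$. The functions $\psi_*$ and $t^\nu\nabla\psi_*$ are $t$-multipliers of norm $O(1)$. They vanish off $\mathcal A_n$, because $N_{2n}\ge1$ there. For $|\dd|\le1$ it follows that
\[
\|\dd\nabla\psi_*\|\lesssim t^{-2}\min(\pi_n,|\dd|)^{1/2}\le t^{-2}\pi_n^{3\delta}|\dd|^\alpha .
\]
By Lemma \ref{l:good}, $[\nabla\psi_*]_{1,0}\lesssim16^ne^{-3n}\to0$. So $\ip{V,u^2\nabla\psi_*}\to0$.

Hypercontractivity gives $\|\Gamma(h_s)\|\lesssim\cE(h_s)\lesssim1/s$. As $\Gamma(\psi_*)$ vanishes off $\mathcal A_n$, we get $\cE(\psi_*)\lesssim t^{-1}\pi_n^{1/2}\to0$. Since $u$ is bounded and $\psi_*\to0$ boundedly in probability, $u\psi_*\to0$ in $\cH$. So $\Lambda(u\psi_*)\to0$.

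Altogether $2\Lambda(u)=\cD(1)=0$, which is the assertion.
\end{proof}

\subsection{Concluding Theorem \ref{B}}\label{s:B}

The difference of two solutions is a solution with $f=0$. It vanishes by Proposition \ref{p:energy}, which proves uniqueness.

Let $u^\eps=(1-L^\eps)^{-1}f$. By \eqref{energy}, every sequence $\eps\to0$ has a subsequence along which $u^\eps\to u$ weakly in $\cH$ and weakly-$*$ in $L^\infty$. By Corollary \ref{c:reg}, $u$ satisfies \eqref{class}.

Let $F$ be a test function. By \eqref{energy}, $\kappa_\eps\ip{\nabla u^\eps,\nabla F}\to0$. Corollary \ref{c:reg} and \eqref{u11} bound $[u^\eps]_{1,1}$ uniformly. So by Lemma \ref{l:prod},
\[
\ip{V^\eps,u^\eps\nabla F}=\ip{V^\eps_{[s]},u^\eps\nabla F}+O(s^\delta)
\]
uniformly in $\eps$. Let $\eps\to0$, using Lemma \ref{l:field}(b), and then let $s\to0$. The left side converges to $\ip{V^0,u\nabla F}$. Thus $u$ is the solution, and the whole family converges weakly to it. Finally,
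\[
\limsup_{\eps\to0}\big(\|u^\eps\|^2+\cE(u^\eps)\big)\le\ip{f,u}=\|u\|^2+\cE(u),
\]
so the convergence is strong.\qed

\section{The homogenization theorem}\label{s:hom}

We now prove Theorem \ref{A}. In this section $t$ denotes an arbitrary time.

\subsection{Convergence of the trajectory}

Let $Y^\eps_t=\int_0^tV^\eps(\eta_{t'})\,dt'=X^\eps_t-\sqrt{2\kappa_\eps}\,W_t$. By Lemma \ref{l:field}(a) and \eqref{par},
\begin{equation}\label{Vstar}
s^{\frac12-4\delta}\|V^\eps_{[s]}\|_4\lesssim s^{2\delta}.
\end{equation}
Corollary \ref{c:reg} and \eqref{KV}, applied to the components of $V^\eps$, give $\|Y^\eps_1\|\lesssim1$ for $\eps\le1$. By scaling, $\|Y^1_t\|\lesssim t^\nu$ for $t\ge1$. For $t\le1$ the same bound follows from $\|Y_t^1\|\le t\|V\|$. Scaling back,
\begin{equation}\label{mom}
\|Y^\eps_t-Y^\eps_{t'}\|\lesssim|t-t'|^\nu\qquad\text{for all }t,t'.
\end{equation}
This proves the upper bound in (b). Since $2\nu>1$ and $\kappa_\eps\to0$, Kolmogorov's criterion shows that $X^\eps$ is tight.

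We use the Trotter--Kato theorem in the following form \cite[Theorem IX.2.17]{Ka}. Contraction semigroups $T^\eps_t$ converge strongly if $(1-L^\eps)^{-1}$ converges strongly and if, for each $F$, $\lambda(\lambda-L^\eps)^{-1}F\to F$ as $\lambda\to\infty$, uniformly in $\eps$. The limiting semigroup is determined by the limiting resolvent.

The first condition follows from Theorem \ref{B} and density. For the second we may assume that $F$ and $\nabla F$ are bounded. Then
\[
\|T_t^\eps F-F\|\le\|\nabla F\|_\infty\|X^\eps_t\|+\|F(\omega_t)-F(\omega_0)\|,
\]
which tends to $0$ with $t$, uniformly in $\eps$. So $T^\eps_t$ converges strongly, and the limit depends only on $S$ and $V^0$. For $t_1<\dots<t_n$ the Markov property gives
\[
\E\exp\Big(i\sum_j\xi_j\cdot X^\eps_{t_j}\Big)=\E\Big[e^{-i\sum_j\vartheta_j}\;T^\eps_{t_1}\Big(e^{i\vartheta_1}T^\eps_{t_2-t_1}\big(e^{i\vartheta_2}\cdots T^\eps_{t_n-t_{n-1}}e^{i\vartheta_n}\big)\Big)\Big].
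\]
Hence the finite dimensional distributions converge, and (a) is proved. The limit inherits stationary increments. It is self-similar because $X^\eps_{\lambda t}$ and $\lambda^\nu X_t^{\eps/\lambda}$ have the same law as processes.

\subsection{Non-degeneracy and the effective equation}

Take $n=1$, $\xi_1=\xi$ and $u=(1-L^\eps)^{-1}e^{i\vartheta}$. Then
\[
\varphi(\xi):=\int_0^\infty e^{-t}\,\E e^{i\xi\cdot X^\eps_t}\,dt=\E[ue^{-i\vartheta}],\qquad\E[(\tau_xu)e^{-i\vartheta}]=e^{i\xi\cdot x}\varphi(\xi).
\]
Choose $x=\pi\xi/|\xi|^2$. Corollary \ref{c:reg} gives $2|\varphi(\xi)|\le\|u-\tau_xu\|\lesssim|\xi|^{-(1/2-\delta)/\nu}$, uniformly in $\eps$. So if $\zeta$ is an independent exponential time, the characteristic function of $Z_\zeta$ vanishes at infinity, and $Z_\zeta$ has no atoms. It has the law of $\zeta^\nu Z_1$, so $\PP(Z_1=0)=0$. By Fatou's lemma, $\liminf_{t\to\infty}t^{-\nu}\E|X_t|\ge\E|Z_1|>0$. This completes (b).

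For (c), Corollary \ref{c:reg}, \eqref{KV} and stationarity give
\[
\Big\|Y^\eps_T-\int_0^TV^0_{[s]}(t,X^\eps_t)\,dt\Big\|\lesssim(1+T)\,|V^\eps-V^0_{[s]}|_* .
\]
The right side tends to $0$ as $\eps\to0$ and then $s\to0$. Indeed each term in the supremum defining $|\cdot|_*$ does so by Lemma \ref{l:field}(b), and the small scales are uniformly negligible by \eqref{Vstar}. The fields $V^0_{[s]}$ are continuous, by hypercontractivity and Kolmogorov's criterion. Take any joint limit point of $X^\eps$ and this countable family of fields. Fatou's lemma gives (c).

\subsection{The limit is not Gaussian}

Let $m\ge2$ and suppose that $Z$ is Gaussian. Fix $\theta\in(\frac12,\nu)$, and let $|Z|_\theta$ be the $\theta$-H\"older semi-norm on $[0,1]$. By \eqref{mom} and Fernique's theorem, $\||Z|_\theta\|_q\lesssim\sqrt q$. We show that this is incompatible with the large eddies of $V^0$.

Fix a unit vector $e$. For $\rho\ge1$ let
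\[
\Phi_\rho(x)=\lim_{\eps\to0}\int_0^1e\cdot\big(e^{\rho^2\Delta}V^\eps\big)(t,x)\,dt .
\]
The limit exists in $L^2$ by Lemma \ref{l:field}. Indeed, by \eqref{gap}, the part $(E_{s/2}-E_s)V^\eps$ contributes $O(s^{\nu-1/2})$ uniformly in $\eps$. The variable $\Phi_1(0)$ lies in the $m$-th chaos of the process $(\omega_t)$, and it is non-zero by \eqref{nondeg} below. Such a variable satisfies $\PP(|\Phi_1(0)|>\lambda)\ge\exp(-C\lambda^{2/m})$ for large $\lambda$ \cite[Theorem 6.12]{Ja}. Rescaling $k$ shows that $\Phi_\rho(0)$ has the law of $\rho^{-m\gamma/2}\Phi_1(0)$. So, for a large even integer $q$ and $\rho=\sqrt q$,
\begin{equation}\label{heavy}
\|\Phi_\rho(0)\|_q\gtrsim q^{\frac m2-\frac{m\gamma}4},\qquad\text{where }\frac m2-\frac{m\gamma}4>\frac12 .
\end{equation}
Put $F=e^{\rho^2\Delta}(\Phi_\rho^{q-1})$, a smooth stationary field on $\R^d$. By \eqref{lumley},
\begin{equation}\label{corr}
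\E\int_0^1F(X^\eps_t)\,e\cdot dY^\eps_t=\E\int_0^1F(0)\,e\cdot V^\eps(t,0)\,dt\longrightarrow\E\,\Phi_\rho(0)^q .
\end{equation}

We pass to the limit on the left through the left-point Riemann sums $\Sigma^\eps_n$ of mesh $2^{-n}$. Let $M(x)=|F(x)|+\sup_{|x'-x|\le1}|\nabla F(x')|$. Then
\[
|F(x)-F(x')|\le\big(M(x)+M(x')\big)\min(1,|x-x'|).
\]
By \eqref{lumley}, $M(X^\eps_t)$ has the law of $M(0)$, which has all moments. H\"older's inequality gives $\|F(X^\eps_t)-F(X^\eps_{t'})\|\le C_q|t-t'|^{1/2-\delta}$. With \eqref{mom} we get $\|\Sigma^\eps_{n+1}-\Sigma^\eps_n\|_1\le C_q2^{-n\delta}$, uniformly in $\eps$. For fixed $n$, the variables $\Sigma_n^\eps$ are bounded in $L^{3/2}$. So along a joint limit point $(Z,F)$, the Riemann sums $\Sigma_n$ of $\int_0^1F(Z)\,e\cdot dZ$ satisfy $\E\Sigma_n\to\E\,\Phi_\rho(0)^q$, by \eqref{corr}. We include $\Phi_\rho$ in this joint limit.

Let $\bar F=\int\varrho(x)|\Phi_\rho(\rho x)|^{q-1}dx$. With constants independent of $q$, we have $|F(x)|+\rho|\nabla F(x)|\lesssim(1+|x|/\rho)^{d+1}\bar F$. Young's estimate for Riemann sums then gives
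\[
|\Sigma_n|\lesssim|F(0)|\,|Z|_\theta+|Z|_\theta^2\sup_{|x|\le|Z|_\theta}|\nabla F(x)|\lesssim\rho\,\bar F\,\big(1+|Z|_\theta/\rho\big)^{d+3}.
\]
The last factor is bounded in $L^q$, because $\rho=\sqrt q$. Also $\|\bar F\|_{q/(q-1)}\le\|\Phi_\rho(0)\|_q^{q-1}$. By H\"older's inequality, $\|\Phi_\rho(0)\|_q\lesssim\sqrt q$. This contradicts \eqref{heavy} and completes the proof of Theorem \ref{A}.\qed

\section{Appendix}

\subsection{Bounds on the field: proof of Lemma \ref{l:field}}\label{a:field}

Since $m\gamma<d$, the $m$-fold convolution of $|k|^{\gamma-d}$ is a multiple of $|K|^{m\gamma-d}$. By rearrangement, uniformly in $K'\in\R^d$,
\[
\int_{r_1,\dots,r_m\le1/s}e^{-2s^{2\nu}|k_1+\dots+k_m+K'|^2}\,d\sigma^{\otimes m}\lesssim s^{-m(2-2H)-\nu m\gamma}=s^{2\nu-2}.
\]
In the $l$-th term of \eqref{Veps}, each of the other $l-m$ modes multiplies the squared norm by at most
\[
\eps^{\nu\gamma+2-2H}\int_{r\le1/s}a_\eps^2\,d\sigma\le C(\eps/s)^{2-2H}.
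\]
The numbers $l!|c_l|^2$ are bounded. By hypercontractivity, the $l$-th term of $V^\eps_{[s]}$ therefore has $L^p$ norm $\lesssim s^{\nu-1}\big(C(\eps/s)^{1-H}\big)^{l-m}$. This proves (a) for $U^\eps$, and for $R^\eps$ when $\eps/s$ is below a small constant. Otherwise
\[
\|R^\eps_{[s]}\|_p\le\|R^\eps\|_p=\eps^{\nu-1}\|R^1\|_p\lesssim s^{\nu-1}.
\]
For (b), the remainder tends to $0$ by (a), and the kernel of $U^\eps_{[s]}$ converges by dominated convergence.

For (c), note first that for every $e\ne0$,
\begin{equation}\label{nondeg}
K\mapsto e\cdot\Pi(K)c\quad\text{does not vanish identically.}
\end{equation}
Indeed, if it did, a direction $K\perp c$ would give $e\cdot c=0$. Then $(e\cdot K)(c\cdot K)=0$ for all $K$, which is impossible.

Choose $C_0$ so that, for $t\ge C_0\eps$, we have $a_\eps\ge a_0/2$ on the window $\{|k|\le t^{-\nu},\ 1/t<r\le2/t\}$. Let $U'$ be obtained from $U^\eps$ by restricting all $m$ modes to this window. By \eqref{nondeg} and scaling, the matrix $\Sigma=\E[U'\otimes U']$ is comparable to $t^{2\nu-2}I$. Put $\phi=t^{\nu-1}\Sigma^{-1}U'$, so that $\|\phi\|\lesssim1$.

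Split the kernel of $U^\eps_{[s]}$ according to the number of modes with $r>1/t$. Only the part in which this number is $m$ contributes to $E_t[\phi_iU^\eps_{[s]}]$. This conditional expectation is therefore a constant vector, and it tends to $t^{\nu-1}e_i$ as $s\to0$. Its divergence is $E_t[U^\eps_{[s]}\cdot\nabla\phi_i]$, which thus vanishes. Expanding $\nabla(g\phi_i)$ gives (c).\qed

\subsection{The resolvent at fixed scale: proof of Lemma \ref{l:res}}\label{a:res}

Omit $\eps$ and let $Q=S-\kappa_\eps\Delta$. Consider polynomials in the $e^{\pm i\vartheta_j}$ and in variables $I_1(\phi)$ with $\phi$ of bounded support. They form a core for $Q$, and It\^o's formula gives $L=-Q+V\cdot\nabla$ on them. Since $\|V\cdot\nabla F\|_1\le\|V\|\|\nabla F\|$, the formula extends to the domain of $Q$ if $L$ is regarded as a generator on $L^1$.

There are bounded divergence free fields $V_n\to V$ in $L^2$. To see this, note that $V$ is the limit, as $\rho\to0$, of the divergence of the antisymmetric matrix $(\rho-\Delta)^{-1}(\partial_iV_j-\partial_jV_i)$. It suffices to truncate this matrix and smooth it in space.

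The Lax--Milgram lemma gives $u_n$ in the domain of $Q$ with $(\lambda+Q-V_n\cdot\nabla)u_n=f$. It satisfies \eqref{energy} with equality. Hence
\[
(\lambda-L)u_n=f-(V-V_n)\cdot\nabla u_n\to f\qquad\text{in }L^1 .
\]
So $u_n\to u$ in $L^1$, and weakly in the form domain of $Q$. This proves \eqref{energy}. It also proves \eqref{weak} for bounded $F$ in the form domain, with the last term written as $-\ip{V\cdot\nabla u,F}$. Truncation of $F$ and an integration by parts give \eqref{weak} for test functions.

For \eqref{KV}, write
\[
\int_0^Tf(\eta_t)\,dt=u(\eta_0)-u(\eta_T)+\lambda\int_0^Tu(\eta_t)\,dt+M_T .
\]
The Dynkin martingale $M$ has $\E M_T^2=2T\ip{u,-Lu}$, and $\lambda\|u\|^2+\ip{u,-Lu}=\ip{f,u}$.\qed

\medskip
This proof does not use $\nu>\frac12$, and it also yields Remark \ref{rem}(1). By \eqref{energy} and \eqref{KV} with $\eps=1$ and $\lambda=1/t$,
\[
\|Y^1_t\|^2\lesssim t\int_0^\infty\ip{V,e^{-t'Q}V}\,dt' .
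\]
If $\nu<\frac12$, we can choose $0<\gamma'\le\gamma$ with $m\gamma'<2$ and $m(2-2H)+m\gamma'/2>1$. On the support of $a$ we have $|k|^{\gamma-d}\lesssim|k|^{\gamma'-d}$. The computation in \S\ref{a:field} then bounds the integrand by a multiple of $(t')^{-m(2-2H)-m\gamma'/2}$ for large $t'$. So the integral is finite.

\subsection{Good scales: proof of Lemma \ref{l:good}}\label{a:good}

For $l\ge1$ let $\mathcal W_{j,l}$ be the $\sigma$-field generated by the modes with $2^{j-l}<r\le2^{j+l}$. With $t=2^{-j}$ we claim that
\begin{equation}\label{loc}
\|h_t-\E[h_t\mid\mathcal W_{j,l}]\|\lesssim2^{-(1-H)l}.
\end{equation}
The operators in \eqref{h} are bounded and commute with this conditional expectation. So it is enough to consider $\sum_{s\le t}(s/t)\beta_s$. The terms with $s<2^{1-l}t$ contribute $O(2^{-l})$. For the other terms, $s^{1-\nu}(1+sS)U_{[s/2]}$ involves only rates $r\le2^{j+l}$. The part of its kernel in which some rate is at most $2^{j-l}$ has norm $\lesssim(2^{j-l}s)^{1-H}\le2^{-(1-H)l}$. By hypercontractivity and H\"older's inequality, removing that part changes $\beta_s$ by $O(2^{-(1-H)l})$ in $L^2$. This proves \eqref{loc}.

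Taking martingale differences in $l$, we can write $h_{2^{-j}}=\sum_{l\ge1}h_{j,l}$. Here $h_{j,l}$ is $\mathcal W_{j,l}$-measurable, and $\|h_{j,l}\|_q\le C_q2^{-(1-H)l}$ for every $q$. Let $\rho\in(0,\frac14]$. Choosing first $q$ and then $N$ large, Markov's inequality gives
\[
\PP(\mathcal A_{j,l})\le\rho^{\,l}\quad\text{for all }j,l,\qquad\text{where }\mathcal A_{j,l}=\{|h_{j,l}|>N/(2l^2)\}.
\]
If $h_{2^{-j}}>N$, then $\mathcal A_{j,l_j}$ occurs for some $l_j$. On $\mathcal A_n$, the corresponding intervals $(j-l_j,j+l_j]$ cover a set of length at least $n/2$. Vitali's covering lemma extracts a disjoint subfamily with $\sum l_j\ge n/12$. Events attached to disjoint intervals are independent. Summing over all possible subfamilies,
\[
\PP(\mathcal A_n)\le\rho^{\,n/24}\Big(1+\sum_{l\ge1}\rho^{\,l/2}\Big)^n\le\big(2\rho^{1/24}\big)^n .
\]
It remains to choose $\rho$ with $2\rho^{1/24}\le e^{-1/\delta}$.\qed

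\end{document}
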